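\documentclass[11pt]{article}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=2.7cm]{geometry}
\numberwithin{equation}{section}
\newtheorem{theorem}{THEOREM}[section]
\newtheorem{corollary}[theorem]{COROLLARY}
\newtheorem{lemma}[theorem]{LEMMA}
\newtheorem{proposition}[theorem]{PROPOSITION}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\cA}{\mathcal A}
\newcommand{\cE}{\mathcal E}
\newcommand{\cK}{\mathcal K}
\newcommand{\cX}{\mathcal X}
\newcommand{\cZ}{\mathcal Z}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}

\begin{document}

\noindent{\small\bf Dynamical Systems/Celestial Mechanics}

\vspace{0.3cm}

\noindent{\LARGE\bf The real-analytic non-integrability of the three-body
problem at fixed negative energy and non-zero angular momentum\par}

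\vspace{0.5cm}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent{\bf Abstract.} {\small Take three bodies with arbitrary positive
masses, in the plane or in space, and fix any negative energy and any non-zero
angular momentum. We prove that every real-analytic, or real meromorphic, first
integral on this level is locally constant. The condition on the sign of the
energy is necessary.}

\vspace{0.2cm}

\noindent{\bf La non-int\'egrabilit\'e analytique r\'eelle du probl\`eme des
trois corps \`a \'energie n\'egative et moment cin\'etique non nul fix\'es}

\vspace{0.2cm}

\noindent{\bf R\'esum\'e.} {\small Quelles que soient les trois masses, dans le
plan comme dans l'espace, toute int\'egrale premi\`ere m\'eromorphe r\'eelle sur
un niveau d'\'energie n\'egative et de moment cin\'etique non nul est localement
constante.}

\section{Introduction and results}

Let three bodies of masses $m_1,m_2,m_3>0$ have positions $q_i\in\R^d$, where
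$d=2$ or $3$, and momenta $p_i=m_i\dot q_i$. Their motion is governed by
\begin{equation}\label{ham}
\dot q_i=\frac{\partial H}{\partial p_i},\qquad
\dot p_i=-\frac{\partial H}{\partial q_i},\qquad
H=\sum_i\frac{|p_i|^2}{2m_i}-U,\qquad U=\sum_{i<j}\frac{m_im_j}{r_{ij}},
\end{equation}
where $r_{ij}=|q_i-q_j|$. We keep the centre of mass at rest at the origin. The
classical integrals that remain are the energy $H$ and the angular momentum
$C=\sum q_i\wedge p_i$.

For $c\neq0$, let $M_{h,c}$ be the set of real collision-free states with $H=h$
and $C=c$, other than relative equilibria. These are the only critical points of
$(H,C)$ with $C\ne0$, so $M_{h,c}$ is a real-analytic manifold, of dimension $6$
in the plane and $8$ in space. In the plane, its quotient by rotations is an
energy level of the system with three degrees of freedom studied by Tsygvintsev
\cite{Ts1}. A {\it real meromorphic} function on $M_{h,c}$ is one that is locally
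a quotient of two real-analytic functions.

Bruns \cite{Br} excluded new algebraic integrals of (\ref{ham}), and Poincar\'e
\cite{Po} excluded those that depend analytically on a small mass. For fixed
masses, Tsygvintsev \cite{Ts1,Ts2} used the method of Ziglin \cite{Zi} to show
that the planar problem does not have two additional integrals meromorphic in a
complex neighbourhood of the parabolic Lagrange solution; see also \cite{BW}. He
later excluded a single such integral, except for three values of a mass
parameter \cite{Ts3}. Maciejewski, Przybylska and Combot \cite{MPC} proved that
the planar $n$-body problem is not integrable, by rational functions of
$q,p,r_{ij}$, on any level $(h,c)\neq(0,0)$.

The theorems for fixed masses require the integral to extend far into the
complex domain, around complex collisions. They do not apply to a function that
is analytic only near the real states. The usual way to exclude such a function
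is to construct a chaotic invariant set. Such sets are known in limiting
situations: special masses \cite{Al,Mos}, small angular momentum \cite{Moe} and
large angular momentum \cite{GMPS}.

Here we settle the real problem for all masses and on all the levels with
$c\neq0$.

\begin{theorem}\label{main}
Let $d=2$ or $3$, let the masses be positive, and let $h<0$ and $c\neq0$. Every
real meromorphic first integral of the three-body problem on a connected
component of $M_{h,c}$ is constant.
\end{theorem}

\begin{corollary}\label{dich}
Let $c\neq0$. The level $M_{h,c}$ carries a real-analytic first integral which is
not locally constant if and only if $h\ge0$. In that case it carries
$\dim M_{h,c}-1$ independent ones.
\end{corollary}

The existence of integrals for $h\geq 0$ follows easily from the work of Sundman
\cite{Su}, and we claim no novelty for it. It shows that complex
non-integrability, which holds on these levels too, does not imply real
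non-integrability. We do not treat the case $c=0$.

The proof of Theorem \ref{main} uses neither monodromy groups nor hyperbolic
sets. A solution in which one body escapes from a binary is described by two
limiting conics and by a phase, which compares the motions on them. In Section 3
we show that an integral cannot depend on this phase. Long elliptic excursions of
the third body make the dependence exponentially small, and the
Phragm\'en--Lindel\"of principle makes it zero. By analytic continuation the same
holds for very tight binaries. These exist on every level and, because $c\neq0$,
the third body passes far from them. In Section 4 we compute the energy exchanged
in such a passage, and in Section 5 we deduce that the integral is constant.

The use of long excursions goes back to Alekseev and Moser \cite{Al,Mos}. The
wave maps of Section 2 are a standard tool of scattering theory \cite{DG}. The
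exponentially small exchange of energy was estimated, in the quadrupole
approximation, by Heggie \cite{He}. We also use a theorem of Neishtadt \cite{Ne},
stated below as Lemma \ref{nei}.

\section{The equations of a binary and a distant third body}

Choose units with $m_1+m_2+m_3=1$, and put
\[
\lambda_j=\frac{m_j}{m_1+m_2},\qquad x=q_2-q_1,\qquad
y=q_3-\lambda_1q_1-\lambda_2q_2 .
\]
Divide $H$, $C$ and the symplectic form by $m_3(m_1+m_2)$, keeping the same
letters. Then $\dot y$ is conjugate to $y$. Describe the osculating ellipse of $x$
by Delaunay variables: the mean anomaly $\ell$, its conjugate action $L$, and
$2d-2$ further canonical elements $\eta$. The angular momentum $G$ of the binary
is a function of $\eta$. We only work near ellipses with $0<|G|<L$, which are
neither circles nor segments. With a constant $\nu>0$ we have
$C=G+y\wedge\dot y$ and
\[
H=-\frac{\nu}{2L^2}+E+V,\qquad E=\frac{|\dot y|^2}2-\frac1{|y|},\qquad
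V=\frac1{|y|}-\frac{\lambda_1}{|y+\lambda_2x|}-\frac{\lambda_2}{|y-\lambda_1x|}.
\]
The terms of $V$ of order $0$ and $1$ in $x$ cancel.

Where $V$ is small, we solve $H=h$ for $L$ and take $s=\ell/2\pi$ as the time.
The result is a system in $(y,\dot y,\eta)$, $1$-periodic in $s$, with
Hamiltonian $K=-2\pi L$. Here
\[
K=K_0(E+V),\qquad K_0(E)=-2\pi\Big(\frac{\nu}{2(E-h)}\Big)^{1/2},
\]
and $T=K_0'(E)$ is the period of the unperturbed binary. By the implicit function
theorem,
\begin{equation}\label{K}
K=K_0(E)+K_1,\qquad K_1=TV+O(\|V\|^2).
\end{equation}
In (\ref{K}), $V$ is evaluated at $L=-K_0(E)/2\pi$, and $\|V\|$ is its supremum
for $L$ in a small fixed complex disc around this value. The time $s$ will always
be real, but the other variables may be complex.

Let $f$ be the map from $s=0$ to $s=1$, and let $\phi^s$ be the flow of $K_0(E)$.
Both are symplectic, commute with rotations and preserve $C$. A first integral on
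$M_{h,c}$ restricts, at $s=0$, to an $f$-invariant function $F$ on the manifold
$S=\{C=c\}$.

We describe the osculating conic of $y$ by its canonical elements. These are the
time $t$ since the pericentre and the energy $E$, the argument $\theta$ of the
pericentre and the scalar angular momentum $\Gamma$, and in space the longitude
of the node and its conjugate. The reference plane can be chosen freely in each
local argument. Put
\[
\tau=t/T,\qquad J=K_0(E).
\]
The pair $(\tau,J)$ is canonical and $\phi^s$ is the translation
$\tau\mapsto\tau+s$.

On $S$ we have $y\wedge\dot y=c-G$, so $(\tau,E,z)$ with $z=(\eta,\theta)$ are
coordinates on $S$. For $E\geq0$ let $\cZ_E$ be the set of real $z$ with
$0<|G|<-K_0(E)/2\pi$ and $G\neq c$. This set grows as $E$ decreases. The
definition of $\cZ_0$ uses $h<0$. Let
\[
\cA=\{(E,z): E>0,\ z\in\cZ_E\},\qquad
\Sigma=\{E\in\C:|\arg E|\le 2\pi/5\}\cup\{0\}.
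\]

\begin{lemma}\label{fix}
Consider $d\xi/ds=e_1+P(\xi,s)$, with $\xi\in\C^m$ and $e_1=(1,0,\dots,0)$, on an
interval with right end $s_1\le\infty$. Suppose that $P$ is continuous, and
holomorphic in $\xi$ on the polydisc with centre $\xi_0+se_1$ and non-increasing
radii $\varrho_j(s)$. Suppose that $|P_j|\le\varrho_j(s)\mu(s)$ there, with
$\int\mu\le1/(4m)$. Then there is a unique solution $\xi_0+se_1+u(s)$ with
\[
|u_j(s)|\le\varrho_j(s)\int_s^{s_1}\mu .
\]
If $s_1$ is replaced by $s_2<s_1$, then $u_j(s)$ changes by at most
$2\varrho_j(s)\int_{s_2}^{s_1}\mu$.
\end{lemma}

\begin{proof}
Use the norm $\sup_{j,s}|u_j(s)|/\varrho_j(s)$. By Cauchy's estimates, the
operator
\[
u\mapsto-\int_s^{s_1}P(\xi_0+s'e_1+u(s'),s')\,ds'
\]
is a contraction of ratio $1/2$ of the ball of radius $1/2$. Cutting off $P$
after $s_2$ changes this operator by at most $\int_{s_2}^{s_1}\mu$.
\end{proof}

\begin{lemma}\label{kep}
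Let $E_*\geq0$ and $z_*\in\cZ_{E_*}$. There are $a,\tau_0>0$ such that $K_1$ is
holomorphic and $O(|\tau|^{-2})$ when all the elements other than $\tau$ are
within $a$ of their values at $(E_*,z_*)$, and
\begin{equation}\label{dom}
|\tau|>\tau_0,\qquad|\arg\tau|<a,\qquad\dist(E,\Sigma)<a|\tau|^{-2/3}.
\end{equation}
\end{lemma}

\begin{proof}
We choose first $r_0$ large, then $a$ small, then $\tau_0$ large. On the Kepler
orbit, the distance $r$ equals $r_0$ at a time $t_0$ which is holomorphic in
$(E,\Gamma)$. We continue $r$ along the segment from $t_0$ to $t=T\tau$, whose
direction has argument $O(a)$, by the equation
\[
\dot r=p,\qquad p^2=2E+2/r-\Gamma^2/r^2 .
\]
Write $E=E_1+E_2$ with $E_1\in\Sigma$ and $|E_2|<a|\tau|^{-2/3}$.

Suppose that $|\arg(r-r_0)|\le\pi/3$ on an initial part of the segment. If
$|E_1|\le|\tau|^{-2/3}$, then $p^2=O(|\tau|^{-2/3}+1/|r|)$, and so
$r=O(|\tau|^{2/3})$. In all cases, therefore,
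$|E_1|+1/|r|\geq\kappa|\tau|^{-2/3}$ with $\kappa>0$ independent of $a$. Both
$E_1$ and $1/r$ lie in the acute cone $\Sigma$, and the other terms of $p^2$ are
small compared with their sum. Hence $|\arg p|\le\pi/4$, and $|p|^2|r|$ is bounded
below.

It follows that $r-r_0$ stays in the sector $|\arg|<\pi/3$ on the whole segment,
and that $\re r$ grows at least like the power $2/3$ of the length travelled. So
$1/r=O(|\tau|^{-2/3})$. The true anomaly, whose derivative is $\Gamma/r^2$, stays
bounded. Thus $y/r$ is bounded and $V=O(r^{-3})$.
\end{proof}

We apply Lemma \ref{fix} on $[0,N]$, using $E$ as a coordinate in place of $J$.
We take the radius $\frac a4|\tau+s|^{-2/3}$ for $E$ and the radius $a/4$ for the
other elements. Cauchy's estimates give $\mu(s)=O(|\tau+s|^{-4/3})$, and we obtain
the following.

\begin{corollary}\label{wave}
After decreasing $a$ and increasing $\tau_0$, the map
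$\Psi_N=f^{-N}\circ\phi^N$ is holomorphic at the points of the domain of Lemma
\ref{kep} where $\dist(E,\Sigma)<a|\tau+N|^{-2/3}$. It changes $E$ by
$O(|\tau|^{-1})$ and the other elements by $O(|\tau|^{-1/3})$. Moreover
$\Psi_N-\Psi_k=O(k^{-1/3})$ for $k\le N$.
\end{corollary}

Thus the {\it wave map} $\Psi^+=\lim\Psi_N$ exists for $E\in\Sigma$. It is
continuous up to $E=0$, where it remains holomorphic in the other elements. For
$E$ inside $\Sigma$ it is holomorphic and symplectic. It preserves $C$, and
$f\circ\Psi^+=\Psi^+\circ\phi^1$. Reversing time, we get
$\Psi^-=\lim f^N\circ\phi^{-N}$ for large negative $\tau$.

If $F$ comes from a real meromorphic first integral on $M_{h,c}$, the functions
\[
F^\pm=F\circ\Psi^\pm
\]
are $1$-periodic in $\tau$. They therefore extend to real meromorphic functions on
$\R\times\cA$. The variable $\tau$ modulo $1$ is the phase mentioned in the
introduction.

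\section{The first integrals near the parabolic solutions}

\begin{proposition}\label{phase}
Let $h<0$. For every real meromorphic first integral on $M_{h,c}$, the functions
$F^+$ and $F^-$ do not depend on $\tau$.
\end{proposition}

We need two lemmas. A quantity is called {\it exponentially small} if it is
$O(e^{-\kappa N})$ for some $\kappa>0$ as $N\to\infty$.

\begin{lemma}[Neishtadt \cite{Ne}; see also \cite{BG}]\label{nei}
Let $\cK\subset\R^m$ be compact. Let $f_N=\mathrm{id}+O(1/N)$ be real holomorphic
maps on a fixed complex neighbourhood of $\cK$. On a smaller fixed neighbourhood
there are real holomorphic vector fields $\cX_N=N(f_N-\mathrm{id})+O(1/N)$ such
that the difference between $f_N$ and the flow of $\cX_N$ at time $1/N$ is
exponentially small.
\end{lemma}

\begin{lemma}\label{int}
Let $g_N$ be uniformly bounded holomorphic functions on a domain of $\C$ that
contains a real segment $\Lambda$. Suppose that $g_N$ is exponentially small on an
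$O(1/N)$-dense subset of $\Lambda$. Then $g_N$ is exponentially small on every
compact subset of the domain, with constants that depend only on this subset and
on the data in the hypothesis.
\end{lemma}

\begin{proof}
Let $\Delta$ be the disc with diameter $\Lambda$. After shortening $\Lambda$, the
concentric closed disc ten times larger lies in the domain. Let
$m=\lfloor\delta N\rfloor$ with $\delta$ small. Choose points $x_1,\dots,x_m$ of
the given subset with $|x_i-x_j|\geq|i-j|\,|\Lambda|/(2m)$. On $\Delta$, the sum of
the moduli of the Lagrange basis polynomials is at most
\[
\sum_{j=1}^m\frac{(2m)^{m-1}}{(j-1)!\,(m-j)!}\le(4e)^m .
\]
By Hermite's formula the interpolation error on $\Delta$ is $O(2^{-m})$. Hence
$g_N=O((4e)^me^{-\kappa N}+2^{-m})$ on $\Delta$, which is exponentially small if
$\delta$ is small. The three circles theorem carries this to any compact subset.
\end{proof}

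\begin{proof}[Proof of Proposition \ref{phase}]
It is enough to treat $F^+$, since time can be reversed.

\medskip
{\it Step 1. Bounds for $F$ at large distance.}
By Corollary \ref{wave} and Cauchy's estimates, $(\tau,z)\mapsto\Psi^+(\tau,0,z)$
is an analytic immersion for large $\tau$. Its image is locally a hypersurface
$w=0$ of $S$. Unless $F$ vanishes identically near it, we can write $F=w^kA/B$,
where $k\in\mathbb Z$ and $A,B$ are analytic and not identically zero on $w=0$. So
$F$ or $1/F$ is analytic at each point of a dense open subset of the hypersurface.
The same holds for $\Psi^-$.

Hence, for $z_*$ in a dense subset of $\cZ_0$, there are $\tau_+>\tau_0$ and
$\tau_-<-\tau_0$ with the following property. After composition with a real
M\"obius transformation, $F$ is holomorphic in complex neighbourhoods of the two
points $\Psi^\pm(\tau_\pm,0,z_*)$. Fix such a $z_*$.

For a large integer $N$ put
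\[
\hat\tau=\tau/N,\qquad \hat E=N^{2/3}E .
\]
By the last assertion of Corollary \ref{wave} and the continuity of each $\Psi_k$,
the map $\Psi_N(\tau,N^{-2/3}\hat E,z)$ tends to $\Psi^+(\tau,0,z)$. The
convergence is uniform for $|\hat E|\le a/2$ and $(\tau,z)$ near $(\tau_+,z_*)$.
Now $F\circ\phi^N=F\circ\Psi_N$. So there is $\varrho>0$ such that $F$ extends
holomorphically, with a bound independent of $N$, to
\begin{equation}\label{out}
|\tau-N-\tau_+|<\varrho,\qquad|\hat E|<a/2,\qquad|z-z_*|<\varrho .
\end{equation}
In the same way it extends, with such a bound, to
\begin{equation}\label{in}
|\tilde\tau+N-\tau_-|<\varrho,\qquad|\hat E|<a/2,\qquad|z-z_*|<\varrho ,
\end{equation}
where the body is incoming and $\tilde\tau$ is measured from the next pericentre.
For $E<0$ we have
\[
\tilde\tau=\tau-\Pi,\qquad \Pi=2\pi(-2E)^{-3/2}/T(E),
\]
and $\Pi/N$ tends to $\Pi_0(\hat E)=2\pi(-2\hat E)^{-3/2}/T(0)$.

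\medskip
{\it Step 2. An interpolating flow.}
Fix $0<\rho<a/4$ so small that $\Pi_0>3$ on $[-\rho,0)$. Let
$\Lambda=[-\rho,-\rho/2]$. In the coordinates $(\hat\tau,\hat E,z)$ consider the
compact set
\[
\cK=\Big(\{\hat\tau=1,\ -\rho\le\hat E\le\rho\}\cup
\{\hat E\in\Lambda,\ 1\le\hat\tau\le\Pi_0(\hat E)-1\}\Big)\times\{z_*\}.
\]
We claim that $K_1=O(N^{-2})$ on a fixed complex neighbourhood of $\cK$. Near the
first part of $\cK$ this is Lemma \ref{kep}. Near the second, $N^{-2/3}y$ is the
position at time $T\hat\tau$ on the Kepler ellipse with energy $\hat E$ and
angular momentum $N^{-1/3}\Gamma$. By Kepler's equation, this position and its
length are analytic and non-zero, even at zero angular momentum, as long as the
time is not a multiple of the period. The claim follows.

By Cauchy's estimates,
\[
f(\hat\tau,\hat E,z)=(\hat\tau+1/N,\hat E,z)+O(N^{-2}).
\]
Lemma \ref{nei} gives a vector field $\cX=\partial/\partial\hat\tau+O(1/N)$ near
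$\cK$, whose flow we denote by $\chi^t$. By Gronwall's inequality,
$f^k-\chi^{k/N}$ is exponentially small for $k=O(N)$, along trajectories that stay
near $\cK$.

\medskip
{\it Step 3. The elliptic excursions.}
Let $P(\hat E,z)$ be the point with coordinates $\tau=N+\tau_+$, $\hat E$, $z$.
By (\ref{out}), the function
\[
\Phi(\psi,\hat E,z)=F\big(\chi^{\psi/N}P(\hat E,z)\big)
\]
is holomorphic and uniformly bounded on a fixed complex neighbourhood of
$\{0\}\times[-\rho,\rho]\times\{z_*\}$.

Let $(\hat E,z)$ lie in a small fixed complex neighbourhood of
$\Lambda\times\{z_*\}$. The trajectory of $\cX$ through $P(\hat E,z)$ meets the
hypersurface $\tilde\tau=-N+\tau_-$ at a time $\Theta(\hat E,z)$. By the implicit
function theorem, $\Theta$ is real holomorphic and tends to $\Pi_0(\hat E)-2$ as
$N\to\infty$. By (\ref{in}), the function
\[
\tilde\Phi(\hat E,z)=F\big(\chi^{\Theta}P(\hat E,z)\big)
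\]
is holomorphic and uniformly bounded as well.

Fix real $\psi$ near $0$ and real $z$ near $z_*$. Since $\Pi_0'\neq0$, the values
$\hat E\in\Lambda$ for which $k=N\Theta-\psi$ is an integer form an
$O(1/N)$-dense set. For these values, $f^k$ sends $\chi^{\psi/N}P$ exponentially
close to $\chi^\Theta P$. The function $F$ is $f$-invariant, and by (\ref{in}) it
has Lipschitz constant $O(N)$ in a ball of radius of order $1/N$ around
$\chi^\Theta P$. So $\Phi-\tilde\Phi$ is exponentially small at these values of
$\hat E$. By Lemma \ref{int} it is exponentially small on $\Lambda$.

But $\tilde\Phi$ does not depend on $\psi$. A second application of Lemma
\ref{int} shows that
\begin{equation}\label{flat}
\Phi(\psi,\hat E,z)-\Phi(0,\hat E,z)\quad\hbox{is exponentially small for }
-\rho\le\hat E\le\rho,
\end{equation}
uniformly for real $(\psi,z)$ near $(0,z_*)$.

\medskip
{\it Step 4. The escaping solutions.}
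Let $E>0$ be small, and choose $N$ so that $\rho/4\le\hat E\le\rho/2$. Let
$Q=\Psi^+(N+\tau_+,E,z)$. In the coordinates $(\hat\tau,\hat E,z)$, the curves
\[
t\mapsto\Psi^+(N+\tau_++Nt,E,z),\qquad t\mapsto\chi^tQ
\]
are holomorphic and uniformly bounded in a fixed disc around $t=0$. At the points
$t=k/N\ge0$ the first one equals $f^kQ$, so their difference is exponentially
small there. By Lemma \ref{int} it is exponentially small in a smaller disc, and
in particular at $t=\psi/N$.

By Corollary \ref{wave}, $Q=\chi^{\psi_0/N}P(\hat E_1,z_1)$ with real
$(\psi_0,\hat E_1,z_1)=(0,\hat E,z)+o(1)$. Using (\ref{out}), (\ref{flat}) and the
periodicity of $F^+$, we get
\begin{equation}\label{small}
g(E):=F^+(\tau_++\psi,E,z)-F^+(\tau_+,E,z)=O\big(\exp(-\kappa E^{-3/2})\big)
\end{equation}
for some $\kappa>0$ and all real $(\psi,z)$ near $(0,z_*)$.

\medskip
{\it Step 5. Conclusion.}
The map $\Psi^+$ is continuous at $E=0$, and $F$ is holomorphic near
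$\Psi^+(\tau_+,0,z_*)$. So $g$ is holomorphic and bounded for small $E$ inside
$\Sigma$. In the variable $w=E^{-5/4}$ it is bounded in a half-plane
$\re w\geq w_0$, and by (\ref{small}) it is $O(\exp(-\kappa w^{6/5}))$ on the real
axis.

Let $n>0$. By the Phragm\'en--Lindel\"of principle, $ge^{n(w-w_0)}$ is bounded in
each of the two quadrants of the half-plane. It is therefore bounded by $\sup|g|$
in the half-plane. As $n$ is arbitrary, $g=0$.

Thus $\partial F^+/\partial\tau=0$ for $(\tau,z)$ near $(\tau_+,z_*)$ and small
$E>0$. Since $\cZ_E$ grows as $E$ decreases, every component of $\cA$ contains the
product of an interval $(0,E_1)$ and an open subset of $\cZ_0$. We may take $z_*$
in this subset, and the identity theorem finishes the proof.
\end{proof}

\section{The exchange of energy in a distant encounter}

In this section the unperturbed binary has semi-major axis $1$, which fixes $E-h$
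and $T$. We let $h\to0$ and $\Gamma\to+\infty$. The speed $v=\sqrt{2E}$ then tends
to a limit $v_0>0$, and the impact parameter $b=\Gamma/v$ tends to infinity.

We use the frame of the hyperbola: the first axis points to its pericentre and the
second is along the velocity there. Let $\cE$ be the oriented ellipse of the
binary in this frame. Then $(\tau,E,\Gamma,\cE)$ are coordinates on the quotient
by rotations of the space of the $(y,\dot y,\eta)$. In this frame put
\[
Y=y_1+iy_2,\quad Y^*=y_1-iy_2,\qquad X=x_1+ix_2,\quad X^*=x_1-ix_2 .
\]
Let $X(s)$ be the value of $X$ on $\cE$ at mean anomaly $2\pi s$. With
$\beta=2\pi/(v_0T)$, define
\begin{equation}\label{Ak}
A_k(\cE)=\int_0^1e^{-2\pi iks}\Big(\lambda_1e^{-k\beta\lambda_2X(s)}
+\lambda_2e^{k\beta\lambda_1X(s)}\Big)ds,\qquad k\geq1 .
\end{equation}

\begin{lemma}\label{exch}
Fix a real ellipse $\cE_0$ with eccentricity in $(0,1)$. Let $h$ be small, let
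$\Gamma_0$ be real and large, and let $(\Gamma-\Gamma_0,\cE)$ lie in a small fixed
complex neighbourhood of $(0,\cE_0)$.

\noindent a) Near the real points of this set, $\Psi^+$ is defined for all real
$\tau$. The limit
\[
R=\lim_{k\to\infty}\phi^k\circ f^{-k}\circ\Psi^+
\]
exists there, is analytic and symplectic, and preserves $C$.

\noindent b) Let $D=J\circ R-J$ and $\zeta=b+ivT\tau$. There is a constant
$\sigma_0$ such that $D$ is holomorphic in $(\zeta,\Gamma,\cE)$ for
$\sigma_0<\re\zeta<\Gamma_0/v+1$.

\noindent c) There are constants $B_k\neq0$ such that, as $h\to0$ and
$\Gamma_0\to\infty$,
\[
\sqrt{\Gamma_0}\,D\longrightarrow\sum_{k\geq1}B_kA_k(\cE)e^{-k\beta\zeta},
\]
locally uniformly in $(\zeta,\Gamma-\Gamma_0,\cE)$ for $\re\zeta>\sigma_0$.
\end{lemma}

\begin{proof}
By rotation invariance we may put the frame of the hyperbola in a fixed position,
in which the elements of both conics are regular. Let $E_0$ be the real value of
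$E$ fixed above. We make the canonical change of variables
\[
\tau'=\tau-\frac{i\Gamma}{v^2T},\qquad\theta'=\theta-\frac i2\log\frac E{E_0},
\]
and put $\omega=i\tau'$, so that $\zeta=vT\omega$. Let $\omega_0$ be the value of
$b/(vT)$ at $(E_0,\Gamma_0)$. We let all the new elements other than $\tau'$,
including $E$, vary in complex discs of a small fixed radius. We let $\omega$ vary
in the strip
\begin{equation}\label{strip}
\sigma<\re\omega<\tfrac54\omega_0,
\end{equation}
where $\sigma$ is a large constant. In the estimates, $b$ stands for $|b|$.

We first compare the hyperbola with the straight line $Y_0=b+ivt=\zeta$,
$Y_0^*=b-ivt$. In (\ref{strip}), $|Y_0|$ is of the order of $|\omega|$ and
$|Y_0^*|$ is of the order of $b+|\omega|$. The pericentre is at $\omega=b/(vT)$,
which lies in (\ref{strip}). There
\[
Y=Y^*=b-v^{-2}+O(b^{-1}),\qquad
\dot Y=-\dot Y^*=iv\big(1+v^{-2}b^{-1}+O(b^{-2})\big).
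\]
We integrate Kepler's equations
\[
\ddot Y=-Y^{-1/2}(Y^*)^{-3/2},\qquad\ddot Y^*=-Y^{-3/2}(Y^*)^{-1/2}
\]
along the segment from the pericentre to $\omega$. As long as $Y/Y_0$ and
$Y^*/Y_0^*$ are within $1/2$ of $1$, we get $\dot Y=iv+O(b^{-1})$ and
$\dot Y^*=-iv+O(b^{-1/2})$. Hence
\[
Y-Y_0=O(1+|\omega|/b),\qquad Y^*-Y_0^*=O\big(b^{-1/2}(b+|\omega|)\big),
\]
with constants independent of $\sigma\geq1$. If $\sigma$ and $b$ are large, these
estimates persist in the whole strip.

If $E=E_0$ and $\omega$ stays bounded, then $Y^*/(2b)\to1$ and $t/b\to i/v_0$.
Taylor's formula with integral remainder and dominated convergence then give
\[
Y-\zeta\longrightarrow\zeta_0:=v_0^{-2}
\Big(-2+\int_0^1(1-u)^{1/2}(1+u)^{-3/2}du\Big).
\]

Next we have
\[
|y+\lambda x|^2=YY^*\Big(1+\lambda\Big(\frac XY+\frac{X^*}{Y^*}\Big)
+\lambda^2\frac{x\cdot x}{YY^*}\Big),
\]
and $x$ is bounded. As the terms of $V$ of order $0$ and $1$ in $x$ cancel, $K_1$
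is holomorphic and $O(b^{-1/2}|\omega|^{-5/2})$ in our domain. We apply Lemma
\ref{fix} on $\R$, with constant radii and
$\mu(s)=O(b^{-1/2}|\omega+is|^{-5/2})$. The solution that defines $\Psi^+$ exists
for all real $s$. Its difference $u(s)$ from the unperturbed solution is
$O(b^{-1/2})$ in the new elements, and converges locally uniformly as
$s\to-\infty$. This proves a) and b), with $R=\mathrm{id}+u(-\infty)$.

We have $D=\int_\R\partial_\tau K_1\,ds$ along this solution. Replacing it by the
unperturbed solution, and $K_1$ by $TV$, causes an error $O(1/b)$. For bounded
$\omega$, the function $\sqrt{2b}\,V$ tends to
\[
Y^{-1/2}-\lambda_1(Y+\lambda_2X)^{-1/2}-\lambda_2(Y-\lambda_1X)^{-1/2},
\qquad Y=\zeta+\zeta_0 .
\]
By dominated convergence, $\sqrt{\Gamma_0}\,D$ tends to a non-zero constant times
\[
\int_\R\Big(\lambda_1(Y+\lambda_2X(s))^{-3/2}
+\lambda_2(Y-\lambda_1X(s))^{-3/2}\Big)ds,\qquad Y=\zeta+\zeta_0+iv_0Ts,
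\]
since the integral of $Y^{-3/2}$ is zero. We cut $\R$ into unit intervals and use
the Lipschitz summation formula
\[
\sum_{j\in\mathbb Z}(w+iv_0Tj)^{-3/2}
=\frac{2\beta^{3/2}}{\sqrt\pi}\sum_{k\geq1}k^{1/2}e^{-k\beta w},\qquad\re w>0 .
\]
This gives c).
\end{proof}

\begin{lemma}\label{alg}
There is a real ellipse $\cE_0$, with eccentricity in $(0,1)$, with the following
property. If $\delta\zeta\in\C$ and a real tangent vector $\delta\cE$ at $\cE_0$
satisfy
\[
dA_k(\delta\cE)=k\beta A_k(\cE_0)\,\delta\zeta,\qquad k=1,2,3,
\]
then $\delta\zeta=0$ and $\delta\cE=0$.
\end{lemma}

\begin{proof}
Let $\eps$ be the eccentricity and $u$ the eccentric anomaly, so that
$2\pi s=u-\eps\sin u$. Let $\Omega,\iota,g$ be the node, the inclination and the
argument of the pericentre of $\cE$ in our frame. Then
\[
X=\frac{e^{i\varphi}}{1+|\alpha|}\,(X_-+\alpha X_+),\qquad
X_\pm=\cos u-\eps\pm i\sqrt{1-\eps^2}\sin u,
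\]
where $\varphi=\Omega-g$ and $\alpha=e^{2ig}\cot^2(\iota/2)$. Put
$\alpha=\eps^2(\gamma-1)/4$. In the plane we take retrograde ellipses; then
$\gamma=1$, and $(\eps,\varphi)$ are coordinates. In space we take $\gamma\in\C$
near $0$; then $(\eps,\varphi,\gamma)$ are local coordinates on the
four-dimensional real manifold of ellipses.

Let $w=\eps e^{iu}/2$. The integrand of (\ref{Ak}) is holomorphic for $w\neq0$, so
we may move the contour to $|w|=1$. There, as $\eps\to0$,
\begin{gather*}
X=\frac\eps2e^{i\varphi}\big(w^{-1}-2+\gamma w+O(\eps^2)\big),\\
e^{-2\pi iks}ds=\Big(\frac\eps2\Big)^kw^{-k}e^{kw}\big(1-w+O(\eps^2)\big)
\frac{dw}{2\pi iw}.
\end{gather*}
The bracket in (\ref{Ak}) is $1+\frac12k^2\beta^2\lambda_1\lambda_2X^2+O(X^3)$, and
its first term contributes nothing. So $A_k$ is a non-zero constant times
$\eps^{k+2}e^{2i\varphi}(Q_k(\gamma)+O(\eps))$, where
\[
Q_k(\gamma)=\mathop{\mathrm{Res}}_{w=0}\ w^{-k-1}e^{kw}(1-w)(w^{-1}-2+\gamma w)^2 .
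\]
The remainder is real-analytic in the coordinates up to $\eps=0$. Expanding the
exponential gives
\[
Q_1=\tfrac53-4\gamma,\qquad Q_2=2-4\gamma+\gamma^2,\qquad
Q_3=\tfrac{63}{20}-6\gamma+2\gamma^2 .
\]
None of these vanishes at $\gamma=0$ or at $\gamma=1$.

Put $\delta_1=\delta\eps/\eps-\beta\,\delta\zeta$ and
$\delta_2=\delta\eps/\eps+i\,\delta\var\varphi$. Since $\delta\eps$ and
$\delta\varphi$ are real, $|\delta_2|$ bounds both $|\delta\eps/\eps|$ and
$|\delta\varphi|$. The equations of the lemma become
\[
k\delta_1+2\delta_2+\frac{Q_k'}{Q_k}\,\delta\gamma
=O(\eps)\big(|\delta_2|+|\delta\gamma|\big),\qquad k=1,2,3 .
\]
In the plane $\delta\gamma=0$, and the first two equations give
$\delta_1=\delta_2=0$ when $\eps$ is small. In space, the numbers $Q_k'/Q_k$ at
$\gamma=0$ are $-12/5$, $-2$ and $-40/21$. They are not in arithmetic progression,
so the matrix of the left-hand sides is invertible. Hence
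$\delta_1=\delta_2=\delta\gamma=0$ when $\eps$ is small.
\end{proof}

\begin{corollary}\label{rigid}
Let $\cE$ be real and close to this $\cE_0$, let $h$ be small, and let $\Gamma$ be
real and large. If a real vector $(\delta\tau,\delta\Gamma,\delta\cE)$ satisfies
\[
\partial_\tau D\,\delta\tau+\partial_\Gamma D\,\delta\Gamma
+\partial_{\cE}D\,\delta\cE=0\qquad\hbox{for all }\tau\in\R,
\]
then it is zero.
\end{corollary}

\begin{proof}
Otherwise there are unit vectors with this property along a sequence with
$\cE\to\cE_0$, $h\to0$ and $\Gamma\to\infty$. We may assume that they converge. By
Lemma \ref{exch} b), each identity extends to the strip
$\sigma_0<\re\zeta<\Gamma/v$. We write it in the variables $(\zeta,\Gamma,\cE)$ and
pass to the limit, which is allowed since the convergence in Lemma \ref{exch} c)
implies that of the derivatives. The limit vector satisfies
\[
\sum_{k\geq1}B_k\big(dA_k(\delta\cE)-k\beta A_k\,\delta\zeta\big)e^{-k\beta\zeta}=0,
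\qquad\delta\zeta=\delta\Gamma/v_0+iv_0T\,\delta\tau,
\]
for $\re\zeta>\sigma_0$. Every coefficient vanishes, so $\delta\cE=0$ and
$\delta\zeta=0$ by Lemma \ref{alg}. As $\delta\Gamma$ and $\delta\tau$ are real,
the limit vector is zero, a contradiction.
\end{proof}

\section{Proof of Theorem \ref{main} and of Corollary \ref{dich}}

Let $h<0$ and $c\neq0$. In the plane we may assume $c>0$, by a reflection. Take a
real meromorphic first integral on a component of $M_{h,c}$, and extend it by zero
to the other components.

\begin{lemma}\label{const}
There are states of $M_{h,c}$, with $|y|=1$ and $|x|$ arbitrarily small, in a
neighbourhood of which the integral is constant.
\end{lemma}

\begin{proof}
Let $\cA_0$ be the set of $(E,z)\in\cA$ for which $E$ is large and the ellipse of
the binary, seen in the frame of the hyperbola and scaled to semi-major axis $1$,
is close to $\cE_0$. As $E\to\infty$, the semi-major axis $a_1$ and the angular
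momentum $G$ of the binary tend to $0$. We can therefore prescribe $E$ and the
ellipse, choose $\Gamma$ near $|c|$ so that $|C|=|c|$, and rotate to get $C=c$. So
$\cA_0$ is a non-empty open set.

Take a point of $\cA_0$ at which $F^+$ is analytic. The scaling
$(q,p)\mapsto(q/a_1,\sqrt{a_1}\,p)$ replaces $h$ by $a_1h$ and $\Gamma$ by
$\Gamma/\sqrt{a_1}$. Since $c\neq0$, this puts us in the situation of Section 4.

The definition of $R$ gives $\Psi^-\circ R=\Psi^+$ for large negative $\tau$. By
periodicity, $F^+=F^-\circ R$ on $S$ for all real $\tau$. Proposition \ref{phase}
says that the Hamiltonian vector field of $J$ annihilates $F^+$ and $F^-$. Since
$R$ is symplectic and preserves $C$, the Hamiltonian vector field of
$J\circ R=J+D$ is tangent to $S$ and annihilates $F^+$. Hence so does that of $D$.

Extend $F^+$ locally off $S$ to a real-analytic function $\tilde F$ of the elements
other than $\tau$. We have shown that $\{\tilde F,D\}=0$ on $S$. The Hamiltonian
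vector field of $\tilde F$ has components independent of $\tau$, and it annihilates
$E$. Its image in the quotient by rotations is therefore a vector
$(\delta\tau,\delta\Gamma,\delta\cE)$ as in Corollary \ref{rigid}, and so it is
zero.

Thus, at our point, this vector field is an infinitesimal rotation. This means
that $d\tilde F$ is a linear combination of the components of $dC$, so that
$dF^+=0$ on the tangent space of $S$. The point was arbitrary in a dense open
subset of $\cA_0$. Hence the integral is constant near the corresponding
solutions.

In the original scale, $|x|=O(a_1)$ along these solutions, while $|y|$ takes all
values from $O(\sqrt{a_1})$ to $\infty$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
Lemma \ref{const} holds for each of the three choices of the binary. It remains to
show that every component of $M_{h,c}$ contains one of the states that it provides.
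We return to the normalization (\ref{ham}), and write $I=\sum m_i|q_i|^2$.

Let $\mathcal H$ be the set of planar configurations with $U+h>|c|^2/(2I)$. In
space, planar means orthogonal to $c$. The planar states of $M_{h,c}$ over
$\mathcal H$ form a bundle of $2$-spheres, so those over one component of
$\mathcal H$ lie in one component of $M_{h,c}$.

For a non-collinear configuration let $k(q)$ be the least kinetic energy
compatible with $C=c$. The states over the non-collinear configurations with
$U+h>k$ also form a bundle of $2$-spheres. They are dense in $M_{h,c}$, because
their complement is semialgebraic of smaller dimension. In the plane,
$k=|c|^2/(2I)$. In space, the normal to the triangle is the principal axis with the
largest moment of inertia, which is $I$. Turning this axis towards the line of $c$
decreases $k$ to $|c|^2/(2I)$. So each of these states is joined, inside
$M_{h,c}$, to a planar state over $\mathcal H$ with the same mutual distances.

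For a suitable positive continuous function $\delta$, the planar configurations
with $y\ne0$ and $0<|x|<\delta(|y|)$ form a connected subset of $\mathcal H$. By
Lemma \ref{const}, the preceding paragraph and the identity theorem, the integral
is constant on the corresponding component of $M_{h,c}$. The same holds for the
other two binaries.

Finally, $U$ has no local maximum on a set $I=\mathrm{const}$ of planar
configurations, since its critical points there are Lagrange's minima and Euler's
saddles. Hence, starting from any point of $\mathcal H$ and keeping $I$ fixed, we
can make $U$ arbitrarily large without leaving $\mathcal H$. This brings us
arbitrarily close to a binary collision. So $M_{h,c}$ has no other component.
\end{proof}

\begin{proof}[Proof of Corollary \ref{dich}]
The case $h<0$ is Theorem \ref{main}. Let $h\geq0$. By Sundman's theorem
\cite{Su}, the solutions with $c\neq0$ have no triple collision, and they continue
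through the binary collisions for all real $t$. Near a collision $r_{12}=0$,
Levi-Civita's regularization \cite{LC} gives analytic coordinates on the energy
level in which $r_{12}$ times the vector field is analytic and non-zero. The
functions $q$, $r_{12}$, $r_{12}p$ and $\dot I$ are analytic in these coordinates.

The Lagrange--Jacobi identity gives
$\ddot I=4h+2U\geq\mathrm{const}\cdot I^{-1/2}>0$. So $I$ is strictly convex on
$\R$ and cannot be bounded on a half-line. It follows that every regularized
solution crosses $\dot I=0$ exactly once. The crossing is transversal even at a
collision, since $r_{12}\ddot I\to2m_1m_2$ there.

The values of $q$ and $r_{12}r_{13}r_{23}\,p$ at the crossing are therefore
real-analytic first integrals on $M_{h,c}$. They determine the crossing point
unless it is a collision. Hence their rank is $\dim M_{h,c}-1$ on a dense open set.
\end{proof}

\begin{remark}
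Analyticity cannot be replaced by smoothness in Theorem \ref{main}. A smooth
function with small compact support in $\cA_0$ defines a function on the solutions
of Section 4. These solutions go to infinity uniformly in both directions of time,
so its extension by zero is a non-constant $C^\infty$ first integral on $M_{h,c}$.
\end{remark}

\end{document}
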